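\documentclass[12pt, leqno]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\def\fg{\mathfrak g}
\def\fh{\mathfrak h}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\fc{\mathfrak c}
\def\fn{\mathfrak n}
\def\fp{\mathfrak p}
\def\fq{\mathfrak q}
\def\fs{\mathfrak s}
\def\fz{\mathfrak z}
\def\gev{\fg_{\bar 0}}
\def\Z{\mathbb Z}
\def\bH{\text{\bf H}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ini}{in}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\pf}{\noindent {\bf Proof.} }
\newcommand{\qed}{\hfill $\square$ \medskip}

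\begin{document}

\title{Conjugacy and automorphisms for non-symmetrizable Kac--Moody
algebras and contragredient superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the split Cartan subalgebras of a Kac--Moody algebra are
conjugate, with no assumption of symmetrizability, and that the
algebra determines its generalized Cartan matrix. We also prove the
conjugacy theorem, solve the isomorphism problem and describe the
automorphisms for the infinite dimensional contragredient Lie algebras
of arbitrary irreducible matrices, and for the symmetrizable
Kac--Moody superalgebras.
\end{abstract}

\section{Introduction}

Consider the Kac--Moody algebra of a generalized Cartan matrix $A$
over an algebraically closed field $k$ of characteristic $0$. We show
that its maximal ad-diagonalizable subalgebras form a single orbit of
the adjoint Kac--Moody group, and that the algebra determines $A$ up
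to a permutation of the indices (Corollary \ref{km}). For
symmetrizable $A$ this is the theorem of Peterson and Kac \cite{PK}
(see also \cite{MP} and \cite{Ku}, and \cite{KW} for automorphisms).
Their proof rests on quadratic equations for the orbit of a highest
weight vector. These come from the Casimir operator, which is not
available for other matrices. The later conjugacy theorems for affine
and extended affine Lie algebras (\cite{CEGP}, \cite{CNPY}) and for
Borcherds--Kac--Moody superalgebras (\cite{R}) also concern algebras
with an invariant form. Caprace \cite{C} solved the isomorphism
problem for Kac--Moody \emph{groups} without symmetrizability, but an
isomorphism of Lie algebras is not known beforehand to induce one of
groups. To our knowledge, the non-symmetrizable case has been open
since \cite{PK}.

Our description of automorphisms follows the work of Grantcharov and Pianzola \cite{GP} on
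toroidal Lie superalgebras. They regard the whole superalgebra as a
module over a Levi subalgebra of its even part. An automorphism is
then corrected by a conjugacy theorem and by the Weyl group, until
only a symmetry of the base and a diagonal automorphism are left. In
our situation the conjugacy theorem is the missing step, and we obtain
it as follows. We consider the subalgebras of the
even part that stabilize a complete flag of ``lattices'' in the module
$\fg$, and measure them by a relative dimension. Borel's fixed point
theorem bounds this dimension, and the action of the Levi subalgebras
of rank one shows that the bound is attained on a single orbit. Such a
use of the fixed point theorem is familiar in finite dimension; see in
particular \cite{DKK}.

Integrality of the matrix plays no role. The conjugacy theorem
(Theorem \ref{conj}) and the description of isomorphisms and
automorphisms (Theorem \ref{main}) hold for the infinite dimensional
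contragredient Lie algebra of \emph{any} irreducible matrix with
entries in $k$. They also hold for a class of contragredient
superalgebras that includes the symmetrizable Kac--Moody ones. For
Kac--Moody superalgebras, the bases attached to a \emph{fixed} Cartan
subalgebra were studied in \cite{S} and \cite{GHS}; what we add there
is the conjugacy of the Cartan subalgebras themselves.
Non-symmetrizable matrices with odd indices are not covered.

\section{Notation and conventions}

The field $k$ is algebraically closed of characteristic $0$. Let
$A=(a_{ij})$ be an $n\times n$ matrix over $k$, and let
$\tau\subset\{1,\dots,n\}$. We write $\widetilde\fg(A,\tau)$ for the
contragredient Lie superalgebra of these data (\cite{K1}, \S 2.5;
\cite{K2}, Chapter 1). If $\tau=\emptyset$ and $A$ is a generalized
Cartan matrix, this is the Kac--Moody algebra of $A$. It is convenient
to divide by the center $\fc$, and we set
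$$
\fg=\fg(A,\tau):=\widetilde\fg(A,\tau)/\fc .
$$
The passage back to $\widetilde\fg(A,\tau)$ is explained in Remark
\ref{variants}.

Thus $\fg$ is generated by an even abelian subalgebra $\fh$ of
dimension $n$, and by elements $e_i,f_i$ which are odd exactly when
$i\in\tau$. There is a basis $\Pi=\{\alpha_1,\dots,\alpha_n\}$ of
$\fh^*$, and there are $h_i\in\fh$, such that
$$
[h,e_i]=\alpha_i(h)e_i,\quad [h,f_i]=-\alpha_i(h)f_i,\quad
[e_i,f_j]=\delta_{ij}h_i,\quad \alpha_j(h_i)=a_{ij}.
$$
We have $\fg=\fn_-\oplus\fh\oplus\fn_+$ with
$\fn_\pm=\bigoplus_{\gamma\in\Delta_\pm}\fg^\gamma$, and we put
$\fg^0=\fh$, $\Delta=\Delta_+\cup\Delta_-$ and $Q=\Z\Pi$. Each root
space is finite dimensional and is purely even or purely odd, so roots
have a parity. The height of $\gamma\in Q$ is denoted by $\hgt\gamma$.
The Chevalley automorphism $\omega$ acts by $-1$ on $\fh$ and
interchanges $\fg^\gamma$ and $\fg^{-\gamma}$. Two pairs $(A,\tau)$ are
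{\it equivalent} if they differ by a permutation of the indices and by
multiplying the rows of $A$ by nonzero scalars. Equivalent pairs give
isomorphic algebras.

We assume that $\dim\fg=\infty$, and that $A$ is {\it irreducible}:
any two indices $i\neq j$ are joined by a chain
$i=i_0,i_1,\dots,i_r=j$ with
$a_{i_0i_1}\cdots a_{i_{r-1}i_r}\neq0$. For a generalized Cartan
matrix this just means indecomposable. As in Proposition 1.7 of
\cite{K2}, we then have:
\begin{equation}\label{ideal}
\text{every nonzero ideal of $\fg$ contains $\fg':=[\fg,\fg]$.}
\end{equation}
An element of $\fn_+$ killed by all the $f_i$ generates an ideal
inside $\fn_+$. Hence
\begin{equation}\label{sing}
\text{if $x\in\fn_+$ and $[f_i,x]=0$ for all $i$, then $x=0$,}
\end{equation}
and similarly for $\fn_-$ and the $e_i$. In particular $h_i\neq0$.

\bigskip

We assume finally that $(A,\tau)$ lies in one of three
classes.\footnote{The classes overlap.}

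\medskip

{\bf Class I:} $\tau=\emptyset$, and $A$ is arbitrary.

\medskip

{\bf Class II:} $A$ is symmetrizable, and $Av\neq0$ for every nonzero
column $v$ of nonnegative integers. For example, $A$ may be any
invertible symmetrizable matrix.

\medskip

{\bf Class III:} $A$ is symmetrizable and $\fg$ is affine, that is,
$\fg'$ is a twisted loop algebra of a basic classical Lie superalgebra
(the precise condition is in the Appendix).

\bigskip

The infinite dimensional indecomposable symmetrizable Kac--Moody
superalgebras are all included. Those of finite growth are in Class
III by \cite{vdL}. The others have no isotropic simple root
(\cite{H}), so their matrix is a generalized Cartan matrix of
indefinite type, and they are in Class II by Theorem 4.3 of \cite{K2}.

In Classes II and III we rescale the rows so that $A$ is symmetric.
The invariant form of $\widetilde\fg(A,\tau)$ gives perfect pairings
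$\fg^\beta\times\fg^{-\beta}\to k$, and for a positive root
$\beta=\sum m_i\alpha_i$ we have
\begin{equation}\label{form}
[x,y]=(x,y)h_\beta\quad (x\in\fg^\beta,\ y\in\fg^{-\beta}),
\qquad h_\beta:=\textstyle\sum m_ih_i .
\end{equation}
We will need the following property of these two classes:
\begin{equation}\label{null}
\text{if $\beta>0$ is even and $0\neq y\in\fg^{-\beta}$ is locally
nilpotent, then $h_\beta\neq0$.}
\end{equation}
In Class II, $h_\beta$ is never $0$. For Class III see the Appendix.

The words ``locally nilpotent'' and ``locally finite'' always refer to
the adjoint action on the whole of $\fg$. A subalgebra
$\fa\subset\gev$ is {\it diagonalizable} if $\fg$ is spanned by common
eigenvectors of $\ad\fa$. Such a subalgebra is abelian.

\section{Structure of $\fg$ with respect to $\gev$}

For $m\in\Z$ let $F_m=\bigoplus_{\hgt\gamma\geq m}\fg^\gamma$. Then
$[F_l,F_m]\subset F_{l+m}$ and $\dim F_m/F_{m+1}<\infty$. We set
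$\fb=F_0\cap\gev$.

A {\it lattice} is a subspace $\Lambda$ of $\fg$ such that
$F_m\subset\Lambda\subset F_{-m}$ for some $m$. An {\it even lattice}
is a subspace $\Lambda$ of $\gev$ such that
$F_m\cap\gev\subset\Lambda\subset F_{-m}$ for some $m$. The {\it
volume} of an even lattice is the integer
$$
\vol\Lambda=\dim\Lambda/(\Lambda\cap\fb)-\dim\fb/(\Lambda\cap\fb).
$$

The first lemma is a Lie algebra version of the quasi-centralizer
arguments used for totally disconnected groups in \cite{CRW}.

\begin{lemma}\label{quasi}
Let $J$ be an infinite dimensional $\fh$-submodule of $\fn_+$, and put
$J_m=J\cap F_m$. Assume that $[e_i,J_{m+1}]\subset J_m$ and
$[f_i,J_{m+1}]\subset J_m$ for all $i$ and all large $m$. If $z\in\fg$
commutes with some $J_m$, then $z=0$.
\end{lemma}

\pf The elements that commute with some $J_m$ form an $\fh$-submodule
$C$ of $\fg$. Let $z\in C$ be a weight vector, and let $y$ be one of
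the $e_i,f_i$. The Jacobi identity gives $[[y,z],J_{m+1}]=0$ for large
$m$. So $C$ is an ideal. If $C\neq0$, it contains all the $f_i$ by
(\ref{ideal}). Then $J_m=0$ for large $m$ by (\ref{sing}), and $J$ is
finite dimensional. \qed

\begin{lemma}\label{bounded}
Let $\fa\subset\gev$ be a finite dimensional subalgebra that acts
locally finitely. Then every lattice is contained in an $\fa$-stable
lattice, and contains an $\fa$-stable lattice.
\end{lemma}

\pf Fix $m$. We have $[\fa,F_m]\subset F_m+E$ for some finite
dimensional subspace $E$, which we may enlarge to be $\fa$-stable.
Then $F_m+E$ is an $\fa$-stable lattice containing $F_m$.

Now fix an $\fa$-stable lattice $\Lambda_0\subset F_{-c}$, and let
$m>-c$. We look for an $\fa$-stable lattice inside $F_m$. Let $E$ be
the sum of the $\fg^\gamma$ with $-c\leq\hgt\gamma<m$. By Lemma
\ref{quasi}, applied to $J=\fn_+$ and transported by $\omega$, no
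nonzero element of $E$ commutes with all root spaces of height
$\leq -c-m$. Since $\dim E<\infty$, there is a finite sum $D$ of such
root spaces whose centralizer in $E$ is already $0$. Choose an
$\fa$-stable lattice $\Lambda_1\supset D$, and put
$$
K=\{z\in\Lambda_0 \;|\; [z,\Lambda_1]\subset\Lambda_0\}.
$$
This is an $\fa$-stable lattice. Suppose that $z\in K$ is not in
$F_m$, and let $z'\in E$ be its nonzero component of lowest height. If
$y\in D$ is a root vector, then $[z',y]$ is a homogeneous component of
$[z,y]\in F_{-c}$, and its height is less than $-c$. So $[z',D]=0$, a
contradiction. Thus $K\subset F_m$. \qed

A {\it flag} is a decreasing chain $\Phi=(\Phi_j)_{j\in\Z}$ of
lattices with $\dim\Phi_j/\Phi_{j+1}=1$, such that every lattice lies
between two members of the chain. A subalgebra of $\gev$ is {\it
triangular} if it stabilizes every member of some flag. A {\it
triangular lattice} is a triangular subalgebra which is an even
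lattice. Note that the flag lives in the module $\fg$, and not just in
$\gev$.

Order $Q$ first by height and then lexicographically. This is a total
order compatible with addition. For $0\neq x\in\fg$, let $\ini(x)$ be
the nonzero component of $x$ of smallest weight. For a subspace $V$,
let $\gr V$ be the span of the $\ini(x)$ with $0\neq x\in V$.

\begin{lemma}\label{tri}
(i) The algebra $\fb$ is triangular. So is every finite dimensional
solvable subalgebra of $\gev$ that acts locally finitely.

(ii) If $\fq$ is triangular, then $\fh\cap[\fq,\fq]=0$, and every root
vector in $\fq\cap\fn_-$ is locally nilpotent.

(iii) If $\fq$ is a triangular lattice, then so are $\gr\fq$ and
$\fh+\gr\fq$, and $\vol\gr\fq=\vol\fq$.

(iv) If $x\in\gev$ is locally nilpotent, then $\exp\ad x$ permutes the
triangular lattices and preserves their volumes.
\end{lemma}

\pf (i) Use Lie's theorem to refine the chain $(F_m)$ in the first
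case, and a chain of stable lattices given by Lemma \ref{bounded} in
the second.

(ii) Let $\fq$ stabilize $\Phi$. An element $h\in\fh\cap[\fq,\fq]$
maps $\Phi_j$ into $\Phi_{j+1}$. An eigenvector of $\ad h$ with
nonzero eigenvalue would therefore lie in $\bigcap\Phi_j=0$. So $h=0$.
If $f\in\fq\cap\fn_-$ is a root vector and $v$ is a weight vector,
then all the $(\ad f)^rv$ lie in one lattice, while their heights tend
to $-\infty$. Hence they vanish for large $r$.

(iii) The operation $\gr$ fixes each $F_m$, and it preserves
inclusions and finite codimensions between lattices, and between even
lattices. Also $[\ini(x),\ini(y)]$ is either $0$ or $\ini([x,y])$. So
if $\fq$ stabilizes $\Phi$, then $\gr\fq$ is a subalgebra of the same
volume which stabilizes the flag $(\gr\Phi_j)$. Both $\gr\fq$ and this
flag are $\fh$-stable.

(iv) By Lemma \ref{bounded}, $\exp\ad x$ stabilizes arbitrarily large
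and arbitrarily small lattices. \qed

\begin{lemma}\label{fixed}
Let $\fs$ be a triangular subalgebra, $\fq$ a triangular lattice, and
$M$ an $\fs$-stable subspace of $\fg$ which contains a lattice. There
is a triangular lattice $\fq'$, normalized by $\fs$, such that
$\fs+\fq'$ is triangular and
$$
\vol\fq'=\vol\fq,\qquad \dim(\fq'+M)/M\leq\dim(\fq+M)/M .
$$
\end{lemma}

\pf Let $\fs$ stabilize the flag $\Psi$, and let $\fq$ stabilize the
flag $\Phi$. For each $j$ take the largest $a_j$ and the smallest
$b_j$ with $\Psi_{b_j}\subset\Phi_j\subset\Psi_{a_j}$. Then
$a_j\to\infty$ as $j\to\infty$, and $b_j\to-\infty$ as $j\to-\infty$.
Choose $c>0$ such that $\Psi_c\cap\gev\subset\fq\subset\Psi_{-c}$ and
$\Psi_c\subset M$. For $m\geq0$, let $X_m$ be the set of tuples of
subspaces $(\fq',\Phi'_{-m},\dots,\Phi'_m)$ which satisfy:

\smallskip

(a) $\Psi_c\cap\gev\subset\fq'\subset\Psi_{-c}\cap\gev$,\;
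$\vol\fq'=\vol\fq$,\; and $\dim(\fq'+M)/M\leq\dim(\fq+M)/M$;

(b) the $\Phi'_j$ decrease,
$\Psi_{b_j}\subset\Phi'_j\subset\Psi_{a_j}$, and
$\dim\Phi'_j/\Psi_{b_j}=\dim\Phi_j/\Psi_{b_j}$;

(c) $[\fq',\fq']\subset\fq'$ and $[\fq',\Phi'_j]\subset\Phi'_j$.

\smallskip

\noindent The set $X_m$ contains $(\fq,\Phi_{-m},\dots,\Phi_m)$. Take
$l\geq c$ with $l\geq|a_j|,|b_j|$ for $|j|\leq m$. Then take
$l'\geq l$ so large that $[\Psi_{-l},\Psi_{-l}]\subset\Psi_{-l'}$ and
$[\Psi_{-l},\Psi_{l'}]+[\Psi_{l'},\Psi_{-l}]\subset\Psi_l$. The bracket
induces a bilinear map
$$
\mu:\Psi_{-l}/\Psi_{l'}\times\Psi_{-l}/\Psi_{l'}\to\Psi_{-l'}/\Psi_l .
$$
The subspaces in a tuple are determined by their images in the finite
dimensional space $V=\Psi_{-l'}/\Psi_{l'}$, and (c) is a condition on
these images expressed through $\mu$. All the conditions are closed,
so $X_m$ is a projective variety.

Let $S\subset{\rm GL}(V)$ be the group that preserves $\mu$ and the
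subspaces of $V$ induced by $\gev$, by $M$ and by the $\Psi_j$. It is
solvable, it acts on $X_m$, and its Lie algebra contains the image of
$\fs$. By Borel's fixed point theorem (\cite{B}, Theorem 10.4), the
identity component of $S$ fixes a point of $X_m$. Hence the closed
subset $Y_m\subset X_m$ of $\fs$-stable tuples is not empty.

For fixed $m$, the images of the forgetful maps $Y_{m'}\to Y_m$ form a
decreasing sequence of nonempty closed sets, so they stabilize. It
follows that the inverse limit of the $Y_m$ is not empty. A point of
it consists of an even lattice $\fq'$ and a chain $\Phi'$, which is a
flag by (b). Both are stable under $\fq'$ and under $\fs$. \qed

Call a positive even root $\beta$ {\it principal} if the spaces
$\fg^{\pm\beta}$ are one dimensional, consist of locally nilpotent
elements and generate a copy of $\mathfrak{sl}_2$, and if moreover
$\fb+\fg^{-\beta}$ is a subalgebra. (The term is borrowed from
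\cite{S}.) For a Kac--Moody algebra the principal roots are the simple
roots, by (\ref{sing}).

\begin{lemma}\label{principal}
Let $\beta$ be a positive even root, and let $f\in\fg^{-\beta}$ be
locally nilpotent. If $[\fb,f]\subset\fb+kf$ and $[\fg^\beta,f]\neq0$,
then $\beta$ is principal.
\end{lemma}

\pf Choose $e\in\fg^\beta$ with $h:=[e,f]\neq0$. The space
$\fp=\fb+kf$ is a subalgebra. By the Poincar\'e--Birkhoff--Witt
theorem, the spaces $\Lambda_m=\sum_{r\geq0}(\ad f)^rF_m$ are
$\fp$-submodules of $\fg$. By Lemma \ref{bounded} they are lattices,
with union $\fg$ and intersection $0$. For large $m$, the element $h$
acts on $\Lambda_{-m}/\Lambda_m$ by a nonzero diagonalizable operator.
By Lie's theorem, the algebra spanned by $e,h,f$ is not solvable. So
$\beta(h)\neq0$, and after rescaling $e$ we have an
$\mathfrak{sl}_2$-triple.

For $\gamma\in Q$ consider the $\mathfrak{sl}_2$-module
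$E_\gamma=\bigoplus_{r\in\Z}\fg^{\gamma+r\beta}$. Its weight spaces
are finite dimensional, and the $E_\gamma\cap\Lambda_m$ filter it with
finite dimensional quotients. Each simple subquotient has $0$ or $1$
as a weight, so there are only finitely many of them. Thus
$\dim E_\gamma<\infty$, and $e$ is locally nilpotent. The weights of
$E_0$ are even, its zero weight space is $\fh=kh\oplus\ker\beta$, and
$\ker\beta$ commutes with $e$ and $f$. Hence
$E_0=\mathfrak{sl}_2\oplus\ker\beta$, and $\dim\fg^{\pm\beta}=1$. \qed

The next result is the heart of the matter.

\begin{proposition}\label{key}
Let $\fq$ be a triangular lattice.

(i) We have $\vol\fq\leq0$.

(ii) If $\vol\fq=0$, $\fh\subset\fq$ and $\fq\neq\fb$, then
$\fg^{-\beta}\subset\fq$ for some principal root $\beta$.
\end{proposition}

\pf {\it Case 1: Class I.} Apply Lemma \ref{fixed} with $\fs=\fb$ and
$M=\fg$. Then $\fp=\fb+\fq'$ is triangular. Suppose that $\fp\neq\fb$.
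As $\fp$ contains $\fh$, it contains a root vector of $\fn_-$.
Applying the $e_i$ repeatedly and using (\ref{sing}), we find that
$\fp$ contains some $f_i$. Then $0\neq h_i\in[\fp,\fp]$, against Lemma
\ref{tri} (ii). So $\fq'\subset\fb$, and $\vol\fq=\vol\fq'\leq0$. This
proves (i).

In (ii) we cannot have $\fb\subset\fq$, so $e_i\notin\fq$ for some
$i$. As a module over the Levi subalgebra $kf_i+\fh+ke_i$, the algebra
$\fg$ is the direct sum of this subalgebra and of
$$
M=\bigoplus_{\gamma\neq0,\pm\alpha_i}\fg^\gamma .
$$
Apply Lemma \ref{fixed} with this $M$ and with $\fs=\fh+ke_i$. The
triangular lattice $\fs+\fq'$ has volume at most $0=\vol\fq'$ by (i).
Hence $\fs\subset\fq'$, and
$$
\dim(\fq+M)/M\geq\dim(\fq'+M)/M\geq n+1 .
$$
But $\fq$ is the sum of its intersections with the $\fg^\gamma$, and
$e_i\notin\fq$. Therefore $f_i\in\fq$. By Lemma \ref{tri} (ii), $f_i$
is locally nilpotent, and Lemma \ref{principal} shows that $\alpha_i$
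is principal.

\medskip

{\it Case 2: Classes II and III.} By Lemma \ref{tri} (iii) we may
assume in (i) as well that $\fh\subset\fq$. Put
$\fq^\gamma=\fq\cap\fg^\gamma$. Let $\beta$ be a positive even root
with $\fq^{-\beta}\neq0$. Then $h_\beta\neq0$, by Lemma \ref{tri} (ii)
and (\ref{null}). Since $\fh\cap[\fq,\fq]=0$, formula (\ref{form})
shows that $\fq^\beta$ is orthogonal to $\fq^{-\beta}$. So for every
positive even root $\beta$ we have
\begin{equation}\label{ineq}
\dim\fq^\beta+\dim\fq^{-\beta}\leq\dim\fg^\beta .
\end{equation}
Summing over $\beta$ gives (i).

In (ii), all the inequalities (\ref{ineq}) are equalities. As
$\fq\neq\fb$, there is a positive even root $\beta$ with
$\fq^{-\beta}\neq0$. Take one of least height, and let
$0\neq f\in\fq^{-\beta}$. Let $\gamma$ be a positive even root. If
$\hgt\gamma\geq\hgt\beta$, then $[\fg^\gamma,f]\subset\fb$. If
$\hgt\gamma<\hgt\beta$, then $\fq^{-\gamma}=0$, so
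$\fg^\gamma\subset\fq$ and
$[\fg^\gamma,f]\subset\fq^{\gamma-\beta}=0$, again by the choice of
$\beta$. Finally $[\fg^\beta,f]=kh_\beta\neq0$. By Lemma
\ref{principal}, $\beta$ is principal. \qed

\section{Some subgroups of $\Aut(\fg)$}

We now introduce the groups that appear in the description of
$\Aut(\fg)$, and study how they act on triangular lattices and on
bases. Automorphisms are always assumed to preserve parity.

\subsection{The adjoint group $G$ and its subgroup $N$}

Let $G$ be the group generated by the
$U_{\pm\beta}:=\exp\ad\fg^{\pm\beta}$ with $\beta$ principal. It is
normalized by $\omega$. For a Kac--Moody algebra, $G$ is the usual
adjoint group. If $\beta$ is principal, choose an
$\mathfrak{sl}_2$-triple with $e\in\fg^\beta$ and $f\in\fg^{-\beta}$,
and for $t\in k^\times$ put
$$
n_\beta(t)=\exp(t\ad e)\exp(-t^{-1}\ad f)\exp(t\ad e),\qquad
n_\beta=n_\beta(1).
$$
The automorphism $n_\beta(t)$ stabilizes $\fh$, and acts on $\fh^*$ by
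a reflection $s_\beta$ which does not depend on $t$. It also
stabilizes $\fb+\fg^{-\beta}$. Consequently
\begin{equation}\label{swap}
\text{$n_\beta(t)\fb$ is obtained from $\fb$ by replacing $\fg^\beta$
with $\fg^{-\beta}$.}
\end{equation}
Let $N$ be the group generated by the $n_\beta(t)$. The images of the
principal roots under $N$ are the {\it real} roots. If $\gamma$ is
real, then so is $-\gamma$, the space $\fg^\gamma$ is one dimensional,
and $U_\gamma:=\exp\ad\fg^\gamma$ is a subgroup of $G$.

\subsection{The action of $G$ on Borel subalgebras}

By a {\it Borel subalgebra} we mean a triangular lattice of volume
$0$. By Proposition \ref{key} (i), it is not properly contained in any
triangular lattice. By Lemma \ref{tri} (iv), $G$ permutes the Borel
subalgebras. Two of them, $\fq$ and $\fq'$, are {\it adjacent} if
$\dim\fq/(\fq\cap\fq')=1$. If $\fq$ contains $\fh$, we let $I(\fq)$ be
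the finite set of positive even roots $\gamma$ with
$\fg^\gamma\not\subset\fq$.

\begin{proposition}\label{bruhat}
Let $\fq$ be a Borel subalgebra.

(i) If $\fh\subset\fq$, then $\fq=n_{\beta_1}\cdots n_{\beta_r}\fb$,
where the $\beta_j$ are principal and $r=\dim\fb/(\fb\cap\fq)$. For
each even root $\gamma$, the algebra $\fq$ contains one of
$\fg^{\pm\gamma}$ and meets the other in $0$. The roots in $I(\fq)$
are real.

(ii) In general, $\gr\fq$ is a Borel subalgebra containing $\fh$, and
$\fq=u(\gr\fq)$ for some $u$ in the group generated by the $U_\gamma$
with $\gamma\in I(\gr\fq)$.

(iii) There is a finite chain of Borel subalgebras from $\fb$ to $\fq$
in which consecutive terms are adjacent.
\end{proposition}

\pf (i) We use induction on $r$. If $r=0$, then $\fq=\fb$. Otherwise
$\fq$ contains $\fg^{-\beta}$ for a principal $\beta$, by Proposition
\ref{key} (ii). It does not contain $\fg^\beta$, by Lemma \ref{tri}
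(ii). By (\ref{swap}), $\fq\cap n_\beta\fb$ has codimension $r-1$ in
$n_\beta\fb$, so the induction hypothesis applies to
$n_\beta^{-1}\fq$. This gives the first assertion. The second holds
for $\fb$, and $N$ acts linearly on the roots. For the third, note
that by (\ref{swap}) consecutive terms of the chain
\begin{equation}\label{gallery}
\fb,\quad n_{\beta_1}\fb,\quad n_{\beta_1}n_{\beta_2}\fb,\quad\dots,
\quad n_{\beta_1}\cdots n_{\beta_r}\fb
\end{equation}
differ by the exchange of two opposite real root spaces.

(ii) By Lemma \ref{tri} (iii), $\gr\fq$ is a Borel subalgebra and
$\fh+\gr\fq$ is a triangular lattice. Hence $\fh\subset\gr\fq$. Choose
$h\in\fh$ such that the $\alpha_i(h)$ are linearly independent over
$\mathbb Q$. Then $\fq$ contains an element $h+z$ with $z\in\fn_+$.
Suppose that $z\neq0$, and let $\ini(z)\in\fg^\gamma$.

If $\gamma\notin I(\gr\fq)$, then $\ini(z)=\ini(y)$ for some
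$y\in\fq\cap\fn_+$, and we replace $z$ by $z-y$. If
$\gamma\in I(\gr\fq)$, then $\gamma$ is real, and we apply
$\exp\ad\big(\gamma(h)^{-1}\ini(z)\big)$ to $\fq$ and to $h+z$. This
automorphism changes neither $\gr\fq$ nor any $F_m$. In both cases the
new $z$ has only components of weight greater than $\gamma$.

Fix $m$ with $F_m\cap\gev\subset\fq$; this inclusion persists
throughout. After finitely many steps we have $z\in F_m$. So
$h\in u^{-1}\fq$ for some $u$ of the required form. The eigenspaces of
$\ad h$ are the $\fg^\gamma$, and therefore
$u^{-1}\fq=\gr(u^{-1}\fq)=\gr\fq$.

(iii) Apply $u$, which stabilizes $\fb$, to the chain (\ref{gallery})
for $\gr\fq$. \qed

The images of the Borel subalgebras under $\omega$ will be called {\it
negative Borel subalgebras}. By Proposition \ref{bruhat}, they form
the $G$-orbit of $\omega(\fb)$. The following is the usual gallery
argument for the Birkhoff decomposition.

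\begin{lemma}\label{birkhoff}
Let $\fq$ be a Borel subalgebra and $\fq^-$ a negative one. There is
$g\in G$ such that $g\fq=\fb$ and $\fh\subset g\fq^-$.
\end{lemma}

\pf Call a pair $(\fq,\fq^-)$ good if $g(\fq\cap\fq^-)\supset\fh$ for
some $g\in G$. By Proposition \ref{bruhat} (i), we can then also
arrange that $g\fq=\fb$. The pairs $(g\fb,g\omega(\fb))$ are good, so
every $\fq^-$ occurs in a good pair. By Proposition \ref{bruhat}
(iii), it is enough to show that if $(\fq,\fq^-)$ is good and $\fq'$
is adjacent to $\fq$, then $(\fq',\fq^-)$ is good.

We may assume that $\fq=\fb$ and $\fh\subset\fq^-$. Write
$\fq'=u(\gr\fq')$ as in Proposition \ref{bruhat} (ii). Since $u$
stabilizes $\fb$, the algebra $\gr\fq'$ is adjacent to $\fb$. So
$\gr\fq'=n_\beta\fb$ with $\beta$ principal, $I(\gr\fq')=\{\beta\}$,
and $\fq'=\exp(-t\ad e)\,n_\beta\fb$ for some $t\in k$. If $t=0$ we
are done. If $t\neq0$, then $n_\beta\fb=n_\beta(t)\fb$, and hence also
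$\fq'=\exp(-t^{-1}\ad f)\,\fb$. Thus each of the groups $U_\beta$ and
$U_{-\beta}$ has an element which moves $\fq'$ to a subalgebra
containing $\fh$. One of these two groups stabilizes $\fq^-$, because
$\fq^-$ contains one of $\fg^{\pm\beta}$. \qed

\subsection{The diagonal subgroup $\bH$}

Let $\bH=\Hom(Q,k^\times)$, where $\lambda\in\bH$ acts on $\fg^\gamma$
by the scalar $\lambda(\gamma)$. This is the group of all
automorphisms that fix $\fh$ pointwise. Indeed, such an automorphism
multiplies $e_i$ and $f_i$ by scalars, and these are inverse to each
other because $h_i\neq0$.

\subsection{The group $\Aut(\fg,\Pi)$}

A {\it base} is a basis $\Sigma$ of $\fh^*$ consisting of roots, for
which there are $e_\alpha\in\fg^\alpha$ and $f_\alpha\in\fg^{-\alpha}$
($\alpha\in\Sigma$) that generate $\fg$ together with $\fh$, and
satisfy $[e_\alpha,f_{\alpha'}]=0$ for $\alpha\neq\alpha'$. A base
gives a decomposition $\Delta=\Delta_+(\Sigma)\cup\Delta_-(\Sigma)$
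and a height function. The proof of (\ref{sing}) applies to it, so
$[e_\alpha,f_\alpha]\neq0$. The matrix
$\big(\alpha'([e_\alpha,f_\alpha])\big)$ and the set of odd elements
of $\Sigma$ form a pair $(A_\Sigma,\tau_\Sigma)$, well defined up to
equivalence, and $\fg\simeq\fg(A_\Sigma,\tau_\Sigma)$.

An odd $\alpha\in\Sigma$ is {\it isotropic} if
$\alpha([e_\alpha,f_\alpha])=0$. If $\alpha$ is odd and not isotropic,
then $e_\alpha$ and $f_\alpha$ generate $\mathfrak{osp}(1|2)$, and the
positive multiples of $\alpha$ in $\Delta$ are $\alpha$ and $2\alpha$.
In all other cases the only such multiple is $\alpha$.

Odd roots occur only in Classes II and III. There the invariant form
shows that the zero entries of every $A_\Sigma$ are symmetrically
placed. So each isotropic $\alpha\in\Sigma$ defines an {\it odd
reflection} (see \cite{S}): this is a new base, whose set of positive
roots is obtained from $\Delta_+(\Sigma)$ by replacing $\alpha$ with
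$-\alpha$. Let $\mathcal S$ be the set of bases obtained from $\Pi$ by
sequences of odd reflections. In Class I, $\mathcal S=\{\Pi\}$. All
the bases in $\mathcal S$ have the same positive even roots.

We define $\Aut(\fg,\Pi)$ to be the group of automorphisms that
stabilize $\fh$ and send $\Pi$ into $\mathcal S$. By the previous
subsection, $\Aut(\fg,\Pi)/\bH$ is in bijection with the set of
ordered bases $(\beta_1,\dots,\beta_n)$ in $\mathcal S$ whose matrix
is $A$ up to scaling of the rows, and in which $\beta_i$ is odd
exactly when $i\in\tau$. For a Kac--Moody algebra this quotient is the
group of symmetries of the Dynkin diagram.

For Kac--Moody algebras the next result is Proposition 5.9 of
\cite{K2}, and for Kac--Moody superalgebras see \cite{S}. The proof
below does not need any integrality.

\begin{proposition}\label{bases}
If $\Pi'$ is a base, then $w\Pi'\in\mathcal S$ or
$-w\Pi'\in\mathcal S$ for some $w\in N$.
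\end{proposition}

\pf Let $\hgt'$ be the height function of $\Pi'$, and let
$c=\max_i|\hgt'\alpha_i|$. Only finitely many roots satisfy
$|\hgt'\gamma|\leq c$. Choose $m_0>0$ such that none of them has
height $\geq m_0$. Let $J^+$ (resp.\ $J^-$) be the sum of the
$\fg^\gamma$ with $\hgt\gamma\geq m_0$ and $\hgt'\gamma>0$ (resp.\
$\hgt'\gamma<0$). Adding $\pm\alpha_i$ to such a $\gamma$ does not
change the sign of $\hgt'\gamma$. Hence $[e_i,J^\pm]\subset J^\pm$ and
$[f_i,J^\pm\cap F_{m_0+1}]\subset J^\pm$. In particular $J^+$ and
$J^-$ are ideals of $\fn_+$ with zero intersection, so they commute.
By Lemma \ref{quasi}, they are not both infinite dimensional.
Replacing $\Pi'$ by $-\Pi'$ if necessary, we may assume that
$\Delta_+\cap\Delta_-(\Pi')$ is finite.

For $\Sigma\in\mathcal S$ the number
$d=|\Delta_+(\Sigma)\cap\Delta_-(\Pi')|$ is then finite. We argue by
induction on $d$. If $d=0$, the two bases have the same positive
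roots, so $\Pi'=\Sigma$. If $d>0$, some $\alpha\in\Sigma$ lies in
$\Delta_-(\Pi')$. If $\alpha$ is odd and isotropic, the odd reflection
of $\Sigma$ at $\alpha$ lowers $d$.

Otherwise put $\beta=\alpha$ and $f=f_\alpha$ if $\alpha$ is even, and
put $\beta=2\alpha$ and $f=[f_\alpha,f_\alpha]$ if $\alpha$ is odd.
Let $\gamma\in Q$. For large $r$, if $\gamma-r\beta$ is a root, it
lies in the finite set $\Delta_-(\Sigma)\cap\Delta_+(\Pi')$. So $f$ is
locally nilpotent. Since $\alpha\in\Sigma$, we have
$[\fb,f]\subset\fb+kf$ and $[\fg^\beta,f]\neq0$. By Lemma
\ref{principal}, $\beta$ is principal. The reflection $s_\beta$
changes the sign of the multiples of $\alpha$, and permutes the other
elements of $\Delta_+(\Sigma)$. So replacing $\Pi'$ by $n_\beta\Pi'$
lowers $d$. \qed

\section{Conjugacy and abstract automorphisms of $\fg$}

We keep the assumptions of \S 2: the matrix $A$ is irreducible,
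$\dim\fg=\infty$, and $(A,\tau)$ is in Class I, II or III.

\begin{proposition}\label{solv}
Let $\fa\subset\gev$ be a finite dimensional solvable subalgebra that
acts locally finitely. Then $\fa$ lies in a Borel subalgebra.
Moreover, there are $g\in G$ and a finite set $R$ of positive real
roots such that $\fh\oplus\bigoplus_{\gamma\in R}\fg^\gamma$ is a
subalgebra containing $g\fa$.
\end{proposition}

\pf By Lemma \ref{tri} (i), $\fa$ is triangular. Lemma \ref{fixed},
applied to $\fs=\fa$, to $\fb$ and to $M=\fg$, gives a Borel
subalgebra $\fq$ such that $\fa+\fq$ is a triangular lattice. Hence
$\fa\subset\fq$. Applying this to $\omega^{-1}(\fa)$, we see that
$\fa$ also lies in a negative Borel subalgebra. By Lemma
\ref{birkhoff}, there is $g\in G$ with
$g\fa\subset\fb\cap\omega(\fq_1)$, where $\fq_1$ is a Borel subalgebra
containing $\fh$. By Proposition \ref{bruhat} (i), this intersection
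has the stated form, with $R=I(\fq_1)$. \qed

\begin{theorem}\label{conj}
Every diagonalizable subalgebra of $\gev$ is conjugate under $G$ to a
subalgebra of $\fh$. In particular, $G$ acts transitively on the
maximal diagonalizable subalgebras of $\gev$.
\end{theorem}

\pf Let $\fa$ be diagonalizable. It is enough to treat the case
$\dim\fa<\infty$, since the conclusion in that case bounds by $n$ the
dimension of every finite dimensional subspace of $\fa$. By
Proposition \ref{solv}, we may assume that $\fa$ lies in a subalgebra
$\fs=\fh\oplus\bigoplus_{\gamma\in R}\fg^\gamma$. Let $\fa_0$ be the
projection of $\fa$ to $\fh$. Choose $x=h+z\in\fa$, with $h\in\fa_0$
and $z\in\fn_+$, such that every $\gamma\in R$ with $\gamma(h)=0$
vanishes on $\fa_0$.

The groups $U_\gamma$ with $\gamma\in R$ stabilize $\fs$ and do not
change projections to $\fh$. Let $\gamma$ be the smallest root such
that $\gamma(h)\neq0$ and $z$ has a nonzero component in $\fg^\gamma$,
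if there is one. An element of $U_\gamma$ removes this component, and
alters otherwise only components of greater weight. After finitely
many such steps we have $[h,z]=0$.

Now $\ad z=\ad x-\ad h$ is a difference of commuting diagonalizable
operators, so it is diagonalizable. It also raises heights. Thus
$\ad z=0$, and $z=0$ by (\ref{sing}). So $h\in\fa$. Any other element
$h'+z'$ of $\fa$ commutes with $h$. Hence $z'$ involves only roots
that vanish on $\fa_0$, and $[h',z']=0$. The same argument gives
$z'=0$. \qed

\begin{corollary}\label{nilp}
A nonzero even root vector is locally nilpotent if and only if its
root is real.
\end{corollary}

\pf Real root vectors are locally nilpotent. For the converse, using
$\omega$, we may take $0\neq x\in\fg^{-\gamma}$ with $\gamma>0$. By
Proposition \ref{solv}, $\fh+kx$ lies in a Borel subalgebra $\fq$. By
Proposition \ref{bruhat} (i), $\gamma$ belongs to $I(\fq)$ and is
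real. \qed

\begin{theorem}\label{main}
(i) Let $(A',\tau')$ be an arbitrary pair. Then
$\fg(A',\tau')\simeq\fg$ if and only if $(A',\tau')$ is equivalent to
$(A_\Sigma,\tau_\Sigma)$ for some $\Sigma\in\mathcal S$. In Class I,
this means that $(A',\tau')$ is equivalent to $(A,\emptyset)$.

(ii) The group $G$ is normal in $\Aut(\fg)$. Every automorphism of
$\fg$ can be written as $\omega^\epsilon g\,\theta$, with
$\epsilon\in\{0,1\}$, $g\in G$ and $\theta\in\Aut(\fg,\Pi)$.
\end{theorem}

\pf Let $\varphi:\fg(A',\tau')\to\fg$ be an isomorphism, and let
$\fh'$ be the standard Cartan subalgebra of the source. By Theorem
\ref{conj}, after composing $\varphi$ with an element of $G$ we may
assume that $\varphi(\fh')\subset\fh$. Equality holds because $\fh'$
is its own centralizer. So $\varphi$ carries the simple roots of the
source to a base $\Pi'$ of $\fg$, whose pair is $(A',\tau')$. By
Proposition \ref{bases}, after composing further with an element of
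$N$, and if necessary with $\omega^{-1}$, we may assume that
$\Pi'\in\mathcal S$. This proves the necessity in (i), and the
sufficiency was noted in \S 4.4.

If $(A',\tau')=(A,\tau)$, the corrected map lies in $\Aut(\fg,\Pi)$.
Since $\omega$ normalizes $G$, we obtain the decomposition in (ii).
Finally, by Corollary \ref{nilp}, $G$ is generated by the exponentials
of all locally nilpotent even root vectors. So it is normalized by
$\Aut(\fg,\Pi)$. \qed

\begin{remark}\label{variants}{\rm
(a) The exponentials that generate $G$ are also defined on
$\widetilde\fg(A,\tau)$. A diagonalizable subalgebra of
$\widetilde\fg(A,\tau)$ has a diagonalizable image in $\fg$, and the
preimage of $\fh$ is the standard Cartan subalgebra. So Theorem
\ref{conj} holds for $\widetilde\fg(A,\tau)$. An isomorphism
$\widetilde\fg(A',\tau')\to\widetilde\fg(A,\tau)$ descends to the
quotients by the centers, so it forces the conclusion of Theorem
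\ref{main} (i).

(b) The proof of Theorem \ref{conj} only needs $\fa$ to be
diagonalizable on $\fg'$. Indeed, $[\fa,\fg]\subset\fg'$ then makes
the action on $\fg$ locally finite, and the last step only uses that
$z$ commutes with the $f_i$. Hence the maximal diagonalizable
subalgebras of $\fg'$ are conjugate as well.}
\end{remark}

We finish with the Kac--Moody case, where the matrix may now be
decomposable.

\begin{corollary}\label{km}
Let $A$ and $A'$ be arbitrary generalized Cartan matrices, and let
$\widetilde\fg(A)$ and $\widetilde\fg(A')$ be their Kac--Moody
algebras.

(i) The maximal diagonalizable subalgebras of $\widetilde\fg(A)$ are
conjugate under the adjoint group.

(ii) We have $\widetilde\fg(A)\simeq\widetilde\fg(A')$ if and only if
$A$ and $A'$ differ by a permutation of the indices.
\end{corollary}

\pf The quotient of $\widetilde\fg(A)$ by its center is the direct sum
of the algebras $\fg_j$ attached to the indecomposable blocks of $A$.
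Each $\fg_j$ is either finite dimensional and simple, or in Class I.

(i) A diagonalizable subalgebra projects to a diagonalizable
subalgebra of each $\fg_j$. Apply Chevalley's conjugacy theorem or
Theorem \ref{conj} to each projection, and use Remark \ref{variants}
(a).

(ii) The condition is clearly sufficient. By (\ref{ideal}), the
minimal nonzero ideals of $\bigoplus\fg_j$ are the $[\fg_j,\fg_j]$,
and $\fg_j$ is the quotient of the direct sum by the centralizer of
$[\fg_j,\fg_j]$. So $\widetilde\fg(A)$ determines the $\fg_j$ up to
order and isomorphism. Each $\fg_j$ determines its block up to
equivalence, by the finite dimensional theory or by Theorem \ref{main}
(i). Since the diagonal entries are all equal to $2$, no scaling of
the rows can occur. \qed

\begin{remark}{\rm
Some authors define the Kac--Moody algebra by the Serre relations
alone. Part (ii) of Corollary \ref{km} holds for that definition too.
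For each indecomposable block, the kernel of the map from the Serre
algebra onto $\fg_j$ is, by (\ref{ideal}), the largest ideal that
contains none of the Chevalley generators $e_i,f_i$ of the block. The
kernel of the map onto $\bigoplus\fg_j$ is therefore the largest ideal
that contains no nonzero perfect ideal generated by root vectors
$e_i,f_i$. It is intrinsic: it is the sum of the center and of two
ideals lying in $\fn_+$ and $\fn_-$, so it contains no nonzero perfect
ideal, whereas every ideal not contained in it contains the derived
algebra of some block, which is perfect. Hence it is the largest ideal
containing no nonzero perfect ideal, and any isomorphism of Serre
algebras descends to the quotients $\bigoplus\fg_j$.}
\end{remark}

\bigskip

\section*{Appendix: Null roots of the affine superalgebras}

Class III consists of the symmetrizable pairs $(A,\tau)$ that have the
following realization (see \cite{vdL}). There are a basic classical
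simple Lie superalgebra $\dot\fg$ and an automorphism $\sigma$ of
$\dot\fg$ of finite order $m$ such that
$$
\fg'\simeq\bigoplus_{j\in\Z}\dot\fg^{(j)}\otimes t^j
\subset\dot\fg\otimes k[t^{\pm1}].
$$
Here $\dot\fg^{(j)}$ is the $\zeta^j$-eigenspace of $\sigma$, for a
primitive $m$th root of unity $\zeta$. Moreover, the span of the $h_i$
corresponds to $\mathfrak t\otimes1$, where $\mathfrak t$ is a Cartan
subalgebra of the fixed algebra of $\sigma$ in $\dot\fg_{\bar0}$.

We verify (\ref{null}). Let $\beta$ be a positive even root with
$h_\beta=0$, and let $0\neq y\in\fg^{-\beta}$. Since $A$ is symmetric,
$\beta(h_i)=\alpha_i(h_\beta)=0$ for all $i$. So
$y\in\fz\otimes k[t^{\pm1}]$, where $\fz$ is the centralizer of
$\mathfrak t$ in the reductive Lie algebra $\dot\fg_{\bar0}$. This
centralizer is a Cartan subalgebra of $\dot\fg_{\bar0}$ (\cite{BM};
see also Lemma 8.1 of \cite{K2}). It acts diagonalizably and
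faithfully on $\dot\fg$. In a basis of eigenvectors, $\ad y$ is
therefore a nonzero diagonal matrix over $k[t^{\pm1}]$, and it is not
nilpotent. As $\fg'$ spans $\dot\fg\otimes k[t^{\pm1}]$ over
$k[t^{\pm1}]$, the element $y$ is not locally nilpotent on $\fg'$.

\end{document}
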